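\documentclass{amsart}
\usepackage{array}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\Sp{\mathrm{Sp}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\begin{document}
\title[Yukawa couplings and arithmetic monodromy]{Sign changes of the Yukawa
coupling and arithmetic monodromy of Calabi-Yau differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for the monodromy group of a fourth order Calabi-Yau
differential equation to be arithmetic. It uses only the local exponents and the
order of the singular points on the real line. If the Yukawa coupling changes
sign an odd number of times between a conifold point and an adjacent point of
maximal unipotent monodromy, then the group is arithmetic. The same holds
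between two conifold points if local Torelli holds between them. Together with
a theorem of Filip, this shows for a natural class of equations that the
monodromy is thin exactly when the Yukawa coupling has no zero. It also decides
the finite index question for all fifteen non-hypergeometric families of
Calabi-Yau threefolds tabulated by Chen, Yang and Yui. Thirteen of the groups
are arithmetic and two are thin. No monodromy matrix is computed.
\end{abstract}
\maketitle

\section{Introduction}

The periods of a one-parameter family of Calabi-Yau $n$-folds satisfy a
Picard-Fuchs equation, and its monodromy group $\Gamma$ preserves a lattice and
a bilinear form. For elliptic curves, and for $K3$ surfaces of Picard number
$19$, the period domain is the upper half-plane. The period map is then dominant
and $\Gamma$ is an arithmetic group. This is why modular forms govern the
equations of order $2$ and $3$.

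When $n=3$ and $h^{2,1}=1$, the equation has order $4$. The period map is now a
curve in a four-dimensional domain, and it gives no such control over $\Gamma$.
Suppose that $\Gamma$ is Zariski dense in $\Sp(4)$. It is called
{\it arithmetic} if it has finite index in the symplectic group of the lattice,
and {\it thin} otherwise. In the arithmetic case $\Gamma$ is a congruence
subgroup \cite{BMS}.

Chen, Yang and Yui \cite{CYY} placed the $14$ hypergeometric monodromy groups
inside explicit congruence subgroups. By numerical computation they did the same
for $15$ non-hypergeometric equations coming from geometry. They left open
whether the index is finite.

The hypergeometric cases are now settled. Seven groups are thin, by Brav and
Thomas \cite{BT}, and seven are arithmetic, by Singh and Venkataramana \cite{SV}
and Singh \cite{Singh}. Filip \cite{Filip} found a Hodge-theoretic reason for
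thinness which is not confined to these cases. Roughly speaking, the group is
thin if the Yukawa coupling has no zero. His condition can be read from the
local exponents (see also \cite{Chmiel}).

To our knowledge there has been no criterion of this kind for arithmeticity. The
known non-hypergeometric examples were treated one at a time. Hofmann and van
Straten \cite{HvS} found six, and a number of double octic families are treated
in \cite{Octic}. The difficulty is that a non-hypergeometric equation is usually
not rigid, so that its monodromy matrices are not determined by the local
exponents.

In this paper we prove such a criterion for equations with real coefficients.
It is a partial converse to Filip's theorem. The proof has three steps.
\begin{enumerate}
\item Complex conjugation splits the cohomology along a real interval into two
Lagrangian planes. The sign of the Yukawa coupling tells us which plane contains
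the cycle that shrinks at each end. An odd number of sign changes makes the two
cycles orthogonal.
\item A comparison argument of Sturm type, based on the Hodge-Riemann relations,
shows that the two cycles are not proportional.
\item Between two conifold points we can now apply the theorem of \cite{SV}.
Between a conifold point and a point of maximal unipotent monodromy we need a
further arithmeticity criterion, which we deduce from a polynomial identity.
\end{enumerate}
The idea that real vanishing cycles of equal parity are orthogonal is classical
in singularity theory (see \cite{ACampo}). The use of \cite{SV} through a pair
of commuting transvections appears in \cite{BDN}.

The results are stated in Section 2. The first two steps are carried out in
Section 3 and the third in Section 4. Section 5 treats the fifteen equations.

\section{Statements of results}

Let $L$ be a fourth order differential operator with coefficients in $\R(z)$.
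We call $L$ a {\it real Calabi-Yau equation} if the following hold.
\begin{enumerate}
\item[(a)] There is an integral variation of Hodge structure of weight $3$ on a
Zariski open subset of $\P^1(\C)$, with Hodge numbers $(1,1,1,1)$ and
polarization $\omega$, and a rational section $\Omega$ of its Hodge line $F^3$,
such that the solutions of $L$ are the periods $\omega(x,\Omega)$, where $x$
runs over the flat sections.
\item[(b)] $L$ has at least one MUM point, as defined below.
\end{enumerate}
No real structure on an underlying family is assumed.

Let $S$ be the set of {\it true} singular points, that is, the points with
non-trivial local monodromy. The other singular points are {\it apparent}. Let
$N_s$ be the logarithm of the unipotent part of the local monodromy at $s$. We
call $s$ a {\it conifold point}, a {\it $K$-point} or a {\it MUM point} if $N_s$
has rank $1$, $2$ or $3$, respectively. The semisimple part of the local
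monodromy may be non-trivial.

Let $\rho_1\le\rho_2\le\rho_3\le\rho_4$ be the local exponents at $s$, and put
$$
  a_s=\rho_2-\rho_1,\qquad b_s=\rho_3-\rho_2 .
$$
These two numbers determine the type of $s$ (Lemma \ref{exponents}). At an
ordinary point $a_s=b_s=1$. At a point $s\notin S$, the condition $a_s=1$ says
that the derivative of the Hodge line does not vanish. By local Torelli, this
holds wherever $z$ is a coordinate on the deformation space of a smooth
Calabi-Yau threefold.

The {\it Yukawa coupling} is the rational function
$Y=\omega(\Omega,\Omega''')$. At a point $s\notin S$ its order has the same
parity as $b_s-1$. For $I\subset\P^1(\C)$ we put
$$
  \nu(I)=\sum_{s\in I}(b_s-1).
$$
Thus, if $I$ is a real interval disjoint from $S$, then $\nu(I)$ is odd exactly
when $Y$, scaled to be real, changes sign an odd number of times on $I$. The
usual apparent singularity has exponents $0,1,3,4$. It has $a_s=1$ and
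contributes $1$ to $\nu$.

\begin{Theorem}\label{main}
Let $L$ be a real Calabi-Yau equation. Let $I$ be an open arc of $\P^1(\R)$
with distinct endpoints $p$ and $q$, where $p$ is a conifold point. The
monodromy group of $L$ is arithmetic in each of the following cases.
\begin{enumerate}
\item[(i)] $q$ is a MUM point, $I\cap S=\emptyset$, and $\nu(I)$ is odd.
\item[(ii)] $q$ is a conifold point, $I\cap S=\emptyset$, $\nu(I)$ is odd, and
$a_s$ is odd for all $s\in I$.
\item[(iii)] $q$ is a conifold point, $I\cap S$ is a single $K$-point with
unipotent monodromy, and $\nu(I)$ is even.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The condition on $a_s$ in (ii) cannot be dropped. Substitute $z=1-t^2$ in the
equation of the mirror quintic. The group remains thin, and $t=0$ is a point
with exponents $0,2,4,6$ lying between two conifold points.
\end{Remark}

Theorem \ref{main} leads to the following dichotomy. Part (i) is due to Filip
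\cite{Filip}.

\begin{Theorem}\label{dichotomy}
Let $L$ be a real Calabi-Yau equation whose true singular points are all
conifold or MUM points. Suppose that every component of $\P^1(\R)\setminus S$
has a conifold point as an endpoint, and that $a_s=1$ for every real
$s\notin S$. Put $\nu=\nu(\P^1(\C)\setminus S)$.
\begin{enumerate}
\item[(i)] If $\nu=0$, then the monodromy group is thin.
\item[(ii)] If $\nu$ is odd, then the monodromy group is arithmetic.
\item[(iii)] If all local monodromies are unipotent and the number of true
singular points is odd, then the monodromy group is arithmetic.
\end{enumerate}
In particular, when $\nu\le1$, the group is thin if and only if $\nu=0$.
\end{Theorem}

The same parity governs an observation of \cite{CYY}. Suppose that the exponents
at $z=0$ are all $0$, and let $y_j=y_0\log^jz/j!+\cdots$, $0\le j\le 3$, be the
Frobenius basis. Put $\varphi_j=y_j/(2\pi i)^j$. Chen, Yang and Yui found that,
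in the basis $\varphi_3,\varphi_2,\varphi_1,\varphi_0$, the monodromy around a
suitable conifold point has the shape
\begin{equation}\label{shape}
  \begin{pmatrix} 1+a & 0 & ab/d & a^2/d \\
  -b & 1 & -b^2/d & -ab/d \\ 0 & 0 & 1 & 0 \\
  -d & 0 & -b & 1-a \end{pmatrix}.
\end{equation}

\begin{Theorem}\label{form}
Let $L$ be a real Calabi-Yau equation with exponents $0,0,0,0$ at $z=0$.
Suppose that the monodromy around $z_1>0$ is a transvection, that $I=(0,z_1)$ is
disjoint from $S$, and that $a_s$ is odd for all $s\in I$.

If $\nu(I)$ is even, then after $z$ is multiplied by a suitable positive
constant, the monodromy around $z_1$ has the shape \eqref{shape}. Here $d\neq0$
and $2b+d/6$ are integers, and $a\in i\R$.

If $\nu(I)$ is odd, then this monodromy fixes $y_0$, so it does not have that
shape, and the monodromy group is arithmetic.
\end{Theorem}

We make no claim here about the arithmetic nature of $a$ or of the scaling
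constant.

The non-hypergeometric equations listed in \cite[Section 5]{CYY} as coming from
geometry are Equations 15--28 and 186 of \cite{AESZ}. They arise in
\cite{BvS,BCKS,Rodland,Tjotta}. Following \cite{CYY}, we take from the
literature that they are Picard-Fuchs equations, which is property (a). Apart
from this we use only their coefficients.

\begin{Theorem}\label{table}
Equations $16$ and $28$ have thin monodromy. Equations $15$, $17$--$27$ and
$186$ have arithmetic monodromy.
\end{Theorem}

\noindent{\bf Example 1.} Equation 17 belongs to the intersection of three
divisors of degree $(1,1,1)$ in $\P^2\times\P^2\times\P^2$. Its Yukawa coupling
is a constant multiple of
$$
  \frac{5-9z}{z^3(1-27z)(1+27z^2)}.
$$
The zero $5/9$ lies between the conifold point $1/27$ and the MUM point
$\infty$. The group is arithmetic by Theorem \ref{main}(i).
\medskip

\noindent{\bf Example 2.} Equation 27 belongs to R\o dland's
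Pfaffian-Grassmannian pair. Its Yukawa coupling is a constant multiple of
$$
  \frac{3-z}{z^3(1-57z-289z^2+z^3)}.
$$
The zero $3$ lies between the conifold points $z_1=0.016\ldots$ and
$z_3=289.1\ldots$. The group is arithmetic by Theorem \ref{main}(ii). The proof
shows that the monodromies around $z_1$ and $z_3$ commute, in agreement with the
numerical matrices in \cite[Example 2]{CYY}.

\begin{Remark}
We do not prove a full converse to Filip's theorem. Our method does not detect
non-real zeros of $Y$, an even number of zeros on an arc disjoint from $S$, or
zeros between two MUM points. It also does not determine the index.
\end{Remark}

\section{The Hodge structure along a real interval}

We first recall how the exponents are related to the Hodge filtration. The next
lemma is known (see \cite{EKMZ,DHT}), and we include the short proof.

\begin{Lemma}\label{exponents}
At every point $s$ we have $\rho_1+\rho_4=\rho_2+\rho_3$. The point is a MUM
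point if $a_s=b_s=0$, a conifold point if $b_s=0<a_s$, and a $K$-point if
$a_s=0<b_s$. If $a_s,b_s>0$, then $N_s=0$. If $s\notin S$, then the variation
extends across $s$, and the maps $H^{3,0}\to H^{2,1}$ and $H^{2,1}\to H^{1,2}$
induced by differentiation vanish at $s$ to orders $a_s-1$ and $b_s-1$.
\end{Lemma}

\begin{proof}
A local cover of degree $m$ multiplies the exponents by $m$, so we may assume
that the local monodromy is unipotent. Let $t$ be a local coordinate and
$\vartheta=t\,d/dt$. By \cite{Schmid}, the Hodge filtration extends to the
canonical extension, and the variation itself extends if the monodromy is
trivial. Choose a basis $g_1,\ldots,g_4$ of the extension such that
$g_1,\ldots,g_i$ span $F^{4-i}$. Then
$$
  \vartheta g_i=t^{m_i}u_ig_{i+1}+\sum_{j\le i}c_{ij}g_j,
$$
where the $u_i$ are units and $g_5=0$. The polarization gives $m_1=m_3$. Since
$N_s$ is a morphism of the limit mixed Hodge structure of type $(-1,-1)$, its
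rank is the number of $i\le3$ with $m_i=0$.

Put $M_i=m_1+\cdots+m_{i-1}$. The vectors $t^{M_i}g_i$ span a
$\vartheta$-stable lattice, which is also spanned by
$g_1,\vartheta g_1,\vartheta^2g_1,\vartheta^3g_1$. Group the indices by the
value of $M_i$. The residues on the old and the new lattice are both block
triangular, and corresponding diagonal blocks differ by the scalar $M_i$. The
old residue is nilpotent. So the exponents of $g_1$ are $M_1,\ldots,M_4$, and
those of $\Omega$ differ from them by a common integer. Hence $a_s=m_1=m_3$ and
$b_s=m_2$.
\end{proof}

If $L$ is a multiple of $(d/dz)^4+r_3(d/dz)^3+\cdots$, then $Y'=-r_3Y/2$. This
follows by differentiating $\omega(\Omega,\Omega')=\omega(\Omega,\Omega'')=0$.
The sum of the exponents at a finite point $s$ is $6-\operatorname{res}_sr_3$.
Therefore
\begin{equation}\label{order}
  \operatorname{ord}_sY=\rho_2+\rho_3-3=2\rho_2+b_s-3 .
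\end{equation}

For the rest of this section, $I$ is an arc of $\P^1(\R)\setminus S$ with
distinct endpoints, at least one of which is a conifold or MUM point. After a
real M\"obius transformation, $I$ is a bounded interval. Let $V$ be the space of
real flat sections over $I$.

If an endpoint $s$ is a conifold point, let $u_s$ be a rational vector spanning
the image of $N_s$. If it is a MUM point, let $u_s$ span the image of $N_s^3$.
Let $\|\cdot\|$ denote the Hodge norm at $z\in I$, and put
$\ell=\big|\log|z-s|\big|$. Schmid's estimate \cite[Theorem 6.6]{Schmid} states
that $\|x\|^2=O(\ell^{\,j-3})$ as $z\to s$, for $x$ in the step $W_j$ of the
monodromy weight filtration. At a conifold point $u_s\in W_2$ and
$u_s^\perp=W_3$. At a MUM point $u_s\in W_0$ and $u_s^\perp=W_4$. In both cases
\begin{equation}\label{decay}
  \|u_s\|\to0,\qquad \|u_s\|\,\|y\|\to0\quad\text{for all }y\in u_s^\perp .
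\end{equation}

\begin{Lemma}\label{split}
After $\Omega$ is multiplied by a constant, there is a decomposition
$V=V^+\oplus V^-$ into Lagrangian planes such that $\omega(x,\Omega)$ is real on
$I$ for $x\in V^+$ and purely imaginary for $x\in V^-$. For each endpoint $s$ we
have $N_sV^\pm\subset V^\mp$. If $s$ is a conifold or MUM point, then $u_s$ lies
in $V^+$ or in $V^-$.
\end{Lemma}

\begin{proof}
The monodromy representation is semisimple \cite[Theorem 7.25]{Schmid}. It
contains a unipotent element with a single Jordan block, so it is absolutely
irreducible. Hence its invariant real form and its invariant bilinear form are
unique up to scalars.

Identify $V\otimes\C$ with the space of solutions near $I$. Since $L$ is real,
$\sigma f(z)=\overline{f(\bar z)}$ defines an antilinear involution of this
space. It conjugates the monodromy along a loop into the monodromy along the
mirror image of that loop. So $\sigma$ normalizes $\Gamma$, and $\sigma V$ is a
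scalar multiple of $V$. After rescaling $\Omega$ we have $\sigma V=V$. Let
$V^\pm$ be the eigenspaces of $\sigma$ on $V$. They have the stated reality
properties.

A small loop around an endpoint $s$ is reversed by the reflection. Thus
$\sigma N_s\sigma=-N_s$, which proves the last two assertions. On $V$ we have
$\sigma^*\omega=\eta\omega$ with $\eta=\pm1$. Take $M=N_s$ at a conifold
endpoint, or $M=N_s^3$ at a MUM endpoint. The quadratic form $\omega(x,Mx)$ has
rank one, and $\sigma$ multiplies it by $-\eta$. A real form of rank one is not
equivalent to its negative, so $\eta=-1$. Hence both eigenspaces are isotropic,
and so they are Lagrangian.
\end{proof}

The equation now splits along $I$ into two real systems of rank two.

\begin{Lemma}\label{system}
There are real analytic functions $\alpha,\beta$ on $I$, vanishing at $s\in I$
to orders $a_s-1$ and $b_s-1$, with the following properties. The function $iY$
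is real and has the sign of $\beta$ away from its zeros and poles. For
$\varepsilon=\pm$, the plane $V^\varepsilon$ is identified with the space of
real solutions $(x_1,x_2)$ of
\begin{equation}\label{ranktwo}
  x_1'=\alpha x_2,\qquad x_2'=\alpha x_1+\varepsilon\beta x_2 .
\end{equation}
Moreover, $\|x\|^2=2(x_1^2+x_2^2)$, and $\omega(x,y)=2(x_1y_1-x_2y_2)$ for
$x\in V^+$ and $y\in V^-$.
\end{Lemma}

\begin{proof}
Put $h(u,v)=i\omega(u,\bar v)$, with the sign of $\omega$ chosen so that $h$ is
positive on $H^{3,0}$ and $H^{1,2}$ and negative on $H^{2,1}$ and $H^{0,3}$. The
real vector space $R=V^-\oplus iV^+$ is stable under complex conjugation, and
$h$ is real and symmetric on it. By Lemma \ref{split}, $\Omega$ takes values in
$R$ along $I$.

Write $\Omega=ge_1$, where $g$ is real, and $e_1$ is an analytic $R$-valued
generator of $H^{3,0}$ with $h(e_1,e_1)=1$. The derivative $e_1'$ lies in
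$R\cap F^2$ and is $h$-orthogonal to $e_1$. So $e_1'=\alpha e_2$, where $\alpha$
is real, and $e_2$ is an analytic $R$-valued generator of $H^{2,1}$ with
$h(e_2,e_2)=-1$. In the same way $e_2'\in R\cap F^1$, $h(e_2',e_2)=0$ and
$h(e_2',e_1)=\alpha$. Thus
$$
  e_1'=\alpha e_2,\qquad e_2'=\alpha e_1+\beta\bar e_2
$$
with $\beta$ real. The orders of vanishing are given by Lemma \ref{exponents}.
We have $e_1'''\equiv\alpha^2\beta\bar e_1$ modulo $F^1$, so
$iY=g^2\alpha^2\beta$.

For $x\in V^+$ put $x_j=\omega(x,e_j)$, and for $x\in V^-$ put
$x_j=-i\omega(x,e_j)$. These functions are real, and
$\omega(x,\bar e_j)=\varepsilon\omega(x,e_j)$ for $x\in V^\varepsilon$. This
gives \eqref{ranktwo}. The last two formulas follow by expanding in the basis
$e_1,e_2,\bar e_2,\bar e_1$. It is orthonormal for the Hodge norm, and
$\omega(e_1,\bar e_1)=-i$, $\omega(e_2,\bar e_2)=i$.
\end{proof}

Note that $\alpha$ and $\beta$ have only finitely many zeros on $I$.

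\begin{Lemma}\label{sign}
Let $s$ be an endpoint of $I$ which is a conifold or MUM point, and let
$x=u_s\in V^\varepsilon$.
\begin{enumerate}
\item[(i)] Near $s$, the function $\varepsilon\beta$ is positive if $s$ is the
left endpoint, and negative if $s$ is the right endpoint.
\item[(ii)] Suppose that $\alpha\ge0$ on $I$. Then $x_1x_2>0$ on all of $I$ if
$s$ is the left endpoint, and $x_1x_2<0$ on all of $I$ if $s$ is the right
endpoint.
\end{enumerate}
\end{Lemma}

\begin{proof}
Complete $x$ to a basis $x,y$ of $V^\varepsilon$, and put
$D=|x_1y_2-x_2y_1|>0$. By \eqref{ranktwo} we have $D'=\varepsilon\beta D$. Since
$V^\varepsilon$ is Lagrangian, $y\in x^\perp$, and \eqref{decay} shows that
$D\to0$ at $s$. As $\beta$ has constant sign near $s$, this proves (i).

For (ii), we compute from \eqref{ranktwo} that
$$
  \left(\frac{x_1x_2}{D}\right)'=\frac{\alpha(x_1^2+x_2^2)}{D}\ge0,
  \qquad (x_1^2)'=2\alpha x_1x_2 .
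$$
The analytic function $x_1^2$ is not identically zero, and it tends to $0$ at
$s$. If $s$ is the left endpoint, the second formula shows that $x_1x_2>0$ at
points arbitrarily close to $s$. The first formula then shows that $x_1x_2>0$
everywhere. The right endpoint is treated in the same way.
\end{proof}

\begin{Proposition}\label{orthogonal}
Suppose that each of the endpoints $p,q$ of $I$ is a conifold or MUM point.
\begin{enumerate}
\item[(i)] If $\nu(I)$ is odd, then $\omega(u_p,u_q)=0$.
\item[(ii)] If $a_s$ is odd for all $s\in I$, then $u_p$ and $u_q$ are linearly
independent. If in addition $\nu(I)$ is even, then $\omega(u_p,u_q)\neq0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The signs of $\beta$ near $p$ and near $q$ are opposite exactly when $\nu(I)$ is
odd. By Lemma \ref{sign}(i), this happens exactly when $u_p$ and $u_q$ lie in
the same plane $V^\varepsilon$. That plane is Lagrangian, which proves (i).

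In (ii), $\alpha$ does not change sign. Replacing $e_2$ by $-e_2$ if necessary,
we may assume that $\alpha\ge0$. Put $x=u_p$ and $y=u_q$. By Lemma
\ref{sign}(ii), the products $x_1x_2$ and $y_1y_2$ are non-zero and have
opposite signs. If $x$ and $y$ lie in the same plane, they are therefore
independent. If they lie in different planes, then $x_1y_1$ and $x_2y_2$ have
opposite signs, so $\omega(x,y)=\pm2(x_1y_1-x_2y_2)\neq0$.
\end{proof}

\section{Arithmeticity of the monodromy groups}

Let $\Lambda$ be a lattice of rank $4$ with a non-degenerate integral
alternating form $\omega$, and let $\Gamma\subset\Sp(\Lambda)$ be Zariski dense.
For $v\in\Lambda$ put $T_v(x)=x+\omega(v,x)v$, and let
$$
  \Delta=\{v\in\Lambda\setminus\{0\}:T_v\in\Gamma\}.
$$
The set $\Delta$ is stable under $\Gamma$. Every transvection in $\Gamma$ has a
non-zero power of the form $T_v$. If $\Delta$ is not empty, it is Zariski dense
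in $\Lambda\otimes\Q$.

We use the following theorem of Singh and Venkataramana
\cite[Theorem 1.2]{SV}. Suppose that $v_1,v_2,v_3\in\Delta$ span a
three-dimensional space $W$ on which $\omega\ne0$. If the group generated by the
$T_{v_i}|_W$ contains a non-trivial element of the unipotent radical of the
isometry group of $W$, then $\Gamma$ is arithmetic.

\begin{Lemma}\label{criteria}
The group $\Gamma$ is arithmetic in each of the following cases.
\begin{enumerate}
\item[(i)] There are linearly independent $v_1,v_2\in\Delta$ with
$\omega(v_1,v_2)=0$.
\item[(ii)] There are $w\in\Delta$ and $r\in\Z$ such that the vectors
$y\in\Delta$ with $\omega(w,y)=r$ lie in infinitely many classes modulo $\Q w$.
\item[(iii)] Some $w\in\Delta$ is fixed by a unipotent element
$\exp N\in\Gamma$ with $N$ of rank at least $2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Choose $v_3\in\Delta$ such that $r_i=\omega(v_i,v_3)\neq0$ for $i=1,2$. The
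span $W$ of $v_1,v_2,v_3$ has dimension $3$, and its radical is spanned by
$e=r_2v_1-r_1v_2$. The element $T_{v_1}^{r_2^2}T_{v_2}^{-r_1^2}$ fixes $v_1$ and
$v_2$, and sends $v_3$ to $v_3+r_1r_2e$. So it is a non-trivial element of the
unipotent radical.

(ii) If $r=0$, apply (i). Otherwise, choose two such vectors $y,y'$ which are
distinct modulo $\Q w$ and congruent modulo $r^2\Lambda$. Then
$\omega(y,y')=jr^2$ for an integer $j$. The vector $y''=T_w^jy'=y'+jrw$ lies in
$\Delta$, and $\omega(y,y'')=0$. Since $\omega(w,y)=\omega(w,y'')\neq0$ and
$y\neq y''$, these two vectors are independent. Now apply (i).

(iii) Choose $y\in\Delta$ with $Ny\notin\Q w$, and apply (ii) to the vectors
$\exp(jN)y$, $j\in\Z$.
\end{proof}

The next result is the criterion needed at a MUM point.

\begin{Proposition}\label{mum}
Suppose that $\Gamma$ contains a unipotent element $U=\exp N$ with $N^3\neq0$,
and that $N^3v=0$ for some $v\in\Delta$. Then $\Gamma$ is arithmetic.
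\end{Proposition}

\begin{proof}
If $Nv=0$, use Lemma \ref{criteria}(iii). If $Nv\neq0$ and $N^2v=0$, then $v$
and $Uv$ are independent vectors in the Lagrangian plane $\ker N^2$, and we use
Lemma \ref{criteria}(i).

Now let $N^2v\neq0$. Replacing $U$ by a power, we may assume that
$$
  v_0=v,\qquad v_1=Nv,\qquad v_2=\tfrac12N^2v
$$
lie in $\Lambda$. They form a basis of the hyperplane $E=\ker N^3=v_2^\perp$,
and $c=\omega(v_0,v_1)$ is a non-zero integer. Put $T=T_v$. In the coordinates
given by this basis,
\begin{align*}
  T^m(\xi_0,\xi_1,\xi_2)&=(\xi_0+mc\xi_1,\ \xi_1,\ \xi_2),\\
  U^k(\xi_0,\xi_1,\xi_2)&=(\xi_0,\ \xi_1+k\xi_0,\ \xi_2+2k\xi_1+k^2\xi_0).
\end{align*}

We first choose a vector $w\in\Delta$ outside $E$. Take $u\in\Delta$ with
$\omega(u,v_2)\neq0$ and $\omega(u,Uv)\neq0$. Put
$h_j=\omega(u,Uv)\,\omega(u,v_j)$, so that $h_2\ne0$, and let
$$
  w=T_u^{\,c^2h_2}(Uv).
$$
The pairings $A,B,C$ of $w$ with $v_0,v_1,v_2$ are
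$$
  A=\omega(w,v_0)=c(ch_2h_0-1),\qquad B=c+c^2h_2h_1,\qquad C=c^2h_2^2 .
$$
Since $C\neq0$, we have $w\notin E$. If $A=0$, we are done by Lemma
\ref{criteria}(i), so assume that $A\neq0$. The greatest common divisor of $C$
and $Ac$ is $c^2$, and it divides $B-c$. Hence there is an integer $k_0$ with
\begin{equation}\label{congruence}
  B-c+Ck_0\equiv0\pmod{Ac}.
\end{equation}

Put $l=-h_2^2$, so that $C=-c^2l$. For integers $m,k,n$ consider
$$
  y=T^mU^kT^lU^nv\in\Delta\cap E .
$$
Its coordinates are
$$
  \xi_1=n+k+clnk,\qquad \xi_0=1+cln+mc\xi_1,\qquad \xi_2=k\xi_1+n(n+k).
$$
We have $Cnk=-c(\xi_1-n-k)$. Substituting this in
$\omega(w,y)=A\xi_0+B\xi_1+C\xi_2$, we obtain the identity
$$
  \omega(w,y)=A+c\,(k+n+Aln-cln^2)+\xi_1\,(B-c+Ck+Acm).
$$
Let $n$ be any multiple of $Ac$, and take
$$
  k=k_0-n-Aln+cln^2 .
$$
Then $k\equiv k_0\pmod{Ac}$. By \eqref{congruence} we can choose $m$ so that the
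last bracket vanishes. We get $\omega(w,y)=A+ck_0$, which does not depend on
$n$.

On the other hand, $\xi_1$ is a cubic polynomial in $n$ with leading coefficient
$c^2l^2$. So we have found infinitely many vectors $y$. They lie in $E$ and
$w\notin E$, so they are distinct modulo $\Q w$. Lemma \ref{criteria}(ii)
completes the proof.
\end{proof}

We can now prove the general theorems.

\begin{proof}[Proof of Theorem \ref{main}]
The identity component of the Zariski closure of $\Gamma$ is reductive and
contains a unipotent element with one Jordan block. Hence it is irreducible. So
it is either $\Sp(4)$ or the symmetric cube of $SL(2)$. The latter contains no
transvection, while a power of the monodromy around $p$ is one. Thus $\Gamma$ is
Zariski dense. At each conifold endpoint $s$ we scale $u_s$ so that
$u_s\in\Delta$.

In case (i), Proposition \ref{orthogonal}(i) gives
$u_p\in u_q^\perp=\ker N_q^3$. Apply Proposition \ref{mum}.

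In case (ii), $u_p$ and $u_q$ are orthogonal and independent by Proposition
\ref{orthogonal}. Apply Lemma \ref{criteria}(i).

In case (iii), choose the real coordinate so that $I=(p,q)$ and the $K$-point is
$0$. Apply Lemma \ref{split} to $(0,q)$, and continue flat sections to $(p,0)$
through the upper half-plane. Near $0$ we can write
$$
  \Omega(z)=\exp\Big(\frac{\log z}{2\pi i}N\Big)\Psi(z),
$$
where $\Psi$ is meromorphic, $\exp N\in\Gamma$, $N$ has rank $2$, and $N^2=0$.
Since $NV^\pm\subset V^\mp$, the operator $iN$ preserves $R=V^-\oplus iV^+$. So
$\Psi$ is $R$-valued for $z>0$, and hence also for $z<0$. It follows that
$\exp(-N/2)\Omega$ is $R$-valued on $(p,0)$. In other words, Lemma \ref{split}
holds on $(p,0)$ with the same $\Omega$ and with the planes $\exp(N/2)V^\pm$.

All exponents on $I$ are integers and $\nu(I)$ is even. By \eqref{order}, $iY$
has the same sign near $p$ as near $q$. Let $u_q\in V^\varepsilon$. Lemma
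\ref{sign}(i) then gives $u_p\in\exp(N/2)V^{-\varepsilon}$. Hence
$Nu_p\in V^\varepsilon$ and $\omega(u_q,Nu_p)=0$. So the vectors
$$
  \exp(jN)u_p=u_p+jNu_p\in\Delta,\qquad j\in\Z,
$$
all have the same pairing with $u_q$. If $Nu_p\notin\Q u_q$, apply Lemma
\ref{criteria}(ii). Otherwise $N$ kills $u_p$ or $u_q$, and we apply Lemma
\ref{criteria}(iii).
\end{proof}

For thinness we use the theorem of Filip \cite{Filip}. It concerns a variation
of type $(1,1,1,1)$ on a hyperbolic curve of finite type. His Assumption A is
that the map $H^{2,1}\to H^{1,2}$ induced by differentiation vanishes nowhere,
including at the punctures, where it is taken in the logarithmic sense. He
proves that the monodromy representation is then log-Anosov. In particular, it
has finite kernel.

By the proof of Lemma \ref{exponents}, Assumption A holds on $\P^1\setminus S$
if
\begin{equation}\label{A}
  b_s=0\ \text{ for } s\in S,\qquad b_s=1\ \text{ for } s\notin S .
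\end{equation}
(One may first pass to a finite \'etale cover on which the local monodromies are
unipotent.) In that case $\Gamma$ is virtually free. An arithmetic subgroup of
$\Sp(4,\Q)$ contains $\Z^2$, so $\Gamma$ has infinite index.

\begin{proof}[Proof of Theorem \ref{dichotomy}]
The group is Zariski dense, as in the proof of Theorem \ref{main}. If $\nu=0$,
then \eqref{A} holds, which proves (i).

The non-real apparent singularities come in conjugate pairs with equal
exponents. So if $\nu$ is odd, then $\nu(I)$ is odd for some component $I$ of
$\P^1(\R)\setminus S$. If the endpoints of $I$ are distinct, Theorem \ref{main}
applies. If they coincide, we first separate them. Choose the real coordinate so
that $I=\R$, and substitute $z=t-1/t$. This maps $(0,\infty)$ diffeomorphically
onto $I$ and replaces $\Gamma$ by a subgroup of finite index. This proves (ii).

In (iii) all exponents are integers. The Fuchs relation reads
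$\sum_s(2\rho_2+b_s-3)=-6$, so $\sum_s(b_s-1)$ is even. Each point of $S$
contributes $-1$ to this sum. Hence $\nu\equiv|S|\pmod2$, and (ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{form}]
The solution $y_0$ is a multiple of the period of $u_0$. So it is fixed by the
monodromy $T$ around $z_1$ exactly when $\omega(u_0,u_{z_1})=0$. By Proposition
\ref{orthogonal}, this happens exactly when $\nu(I)$ is odd. In that case the
group is arithmetic by Theorem \ref{main}(i).

Let $\nu(I)$ be even. Write $\Omega=\sum\varphi_jf_j$ with flat vectors $f_j$.
Invariance of $\omega$ under the monodromy $U$ around $0$ gives
$\omega(f_3,f_0)=\omega(f_1,f_2)$, and $\omega(f_i,f_j)=0$ unless
$i+j\in\{1,3\}$. Letting $z\to0$ in $\omega(\Omega,z\Omega')=0$, we also get
$\omega(f_0,f_1)=0$. So the invariant form on solutions can be scaled so that
$\langle\varphi_3,\varphi_0\rangle=\langle\varphi_1,\varphi_2\rangle=1$, and
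$\langle\varphi_i,\varphi_j\rangle=0$ for $i+j\neq3$.

Put $g=\varphi_0-T\varphi_0\ne0$. This is a multiple of the period of $u_{z_1}$.
Its coefficient $d=\langle g,\varphi_0\rangle$ of $\varphi_3$ is not zero. By
Lemma \ref{split}, $g$ is a multiple of a solution
$y_3+c_2y_2+c_1y_1+c_0y_0$ with real $c_j$. Multiplying $z$ by a positive
constant adds a real constant to $\log z$, and in this way we can make $c_2=0$.
Then
$$
  g=d\varphi_3+b\varphi_1+a\varphi_0,\qquad b/d\in\R,\quad a/d\in i\R .
$$
Since $T$ is a transvection, $Tf=f-\langle g,f\rangle g/d$. This is the matrix
\eqref{shape}. Finally, the trace of $TU^j$ is $4-2bj-dj^3/6$, and it is an
integer for every $j\in\Z$. Hence $d$ and $2b+d/6$ are integers.
\end{proof}

\section{The non-hypergeometric equations}

In this section we prove Theorem \ref{table}. We may substitute a non-constant
real rational function for $z$, or multiply the solutions by the square root of
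a real rational function. Both operations preserve the class of real Calabi-Yau
equations. The first replaces $\Gamma$ by a subgroup of finite index, and the
second does not change $\pm\Gamma$. So neither affects arithmeticity.

Write the operators of \cite{AESZ} as $\sum_{i=0}^4p_i(z)\theta^i$, with
$\theta=z\,d/dz$. Then $\theta(z^3Y)=-(p_3/2p_4)\,z^3Y$. The following table
gives $z^3Y$, up to a constant, and the exponents at $\infty$.
$$
\extrarowheight4pt
\begin{array}{|c||l|c|}\hline
\# & z^3Y & \text{exponents at }\infty\\ \hline
15 & 1/[(1-216z)(1+27z)] & 1/3,\ 2/3,\ 4/3,\ 5/3\\ \hline
16 & 1/[(1-64z)(1-16z)] & 1/2,\ 1,\ 1,\ 3/2\\ \hline
17 & (5-9z)/[(1-27z)(1+27z^2)] & 1,\ 1,\ 1,\ 1\\ \hline
18 & 1/[(1-64z)(1+16z)] & 1/2,\ 3/4,\ 5/4,\ 3/2\\ \hline
19 & (23+34z)/[(1-54z)(1+11z-z^2)] & 2/3,\ 1,\ 1,\ 4/3\\ \hline
20 & (1-18z)/[(1-54z)(1-27z)^2] & 2/3,\ 1,\ 1,\ 4/3\\ \hline
21 & (5+8z)/[(1-32z)(1-16z^2)] & 1,\ 1,\ 1,\ 1\\ \hline
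22 & (7-4z)/[(1-32z)(1+11z-z^2)] & 1,\ 1,\ 1,\ 1\\ \hline
23 & (3-32z)/[(1-32z)(1-16z)^2] & 1,\ 1,\ 1,\ 1\\ \hline
24 & 1/(1-297z-729z^2) & 1/3,\ 2/3,\ 4/3,\ 5/3\\ \hline
25 & 1/(1-176z-256z^2) & 1/2,\ 1/2,\ 3/2,\ 3/2\\ \hline
26 & 1/[(1-108z)(1+4z)] & 1/2,\ 2/3,\ 4/3,\ 3/2\\ \hline
27 & (3-z)/(1-57z-289z^2+z^3) & 1,\ 1,\ 1,\ 1\\ \hline
28 & 1/[(1-64z)(1-z)] & 3/4,\ 1,\ 1,\ 5/4\\ \hline
186 & (19-27z)/[(1+z)(1-35z-243z^2)] & 1,\ 1,\ 1,\ 1\\ \hline
\end{array}
$$

In each case $p_4$ is the denominator of $z^3Y$ times the square of the
numerator. At a simple root of $p_4$ three of the exponents are $0,1,2$, and at
a double root two of them are $0,1$. By \eqref{order} and Lemma
\ref{exponents}, the simple poles in the table have exponents $0,1,1,2$, and the
zeros have exponents $0,1,3,4$. So the simple poles are conifold points and the
zeros are apparent singularities.

Two double poles remain. There the indicial polynomial is
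$\rho(\rho-1)(\rho^2-\rho+\kappa)$, with $\kappa=2/9$ for Equation 20 at
$z=1/27$ and $\kappa=1/4$ for Equation 23 at $z=1/16$. The first point has
exponents $0,1/3,2/3,1$, and its monodromy has order $3$. The second has
exponents $0,1/2,1/2,1$, and it is a conifold point in our sense.

\begin{proof}[Proof of Theorem \ref{table}]
Equations 16 and 28 satisfy \eqref{A}, so their groups are thin.

Seven equations are covered directly by Theorem \ref{main}. In each case the arc
$I$ contains no true singular point and exactly one point with exponents
$0,1,3,4$.
$$
\extrarowheight4pt
\begin{array}{|c||l|c|l|c|}\hline
\# & I & \text{zero of }Y & \text{endpoints} & \text{case}\\ \hline
17 & (1/27,\ \infty) & 5/9 & \text{conifold, MUM} & \text{(i)}\\ \hline
19 & (-\infty,\ (11-5\sqrt5)/2) & -23/34 & \text{conifold, conifold}
   & \text{(ii)}\\ \hline
21 & (-\infty,\ -1/4) & -5/8 & \text{MUM, conifold} & \text{(i)}\\ \hline
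22 & (1/32,\ (11+5\sqrt5)/2) & 7/4 & \text{conifold, conifold}
   & \text{(ii)}\\ \hline
23 & (1/16,\ \infty) & 3/32 & \text{conifold, MUM} & \text{(i)}\\ \hline
27 & (0.016\ldots,\ 289.1\ldots) & 3 & \text{conifold, conifold}
   & \text{(ii)}\\ \hline
186 & (0.024\ldots,\ \infty) & 19/27 & \text{conifold, MUM}
   & \text{(i)}\\ \hline
\end{array}
$$

For five further equations we first remove a point of finite monodromy by a
substitution. The interval $I$ below is in the variable $t$. Its endpoints are
conifold points, it contains no true singular point, and $a_s=1$ throughout.
$$
\extrarowheight4pt
\begin{array}{|c||l|l|c|c|}\hline
\# & z & I & \text{exponents at }t=0 & \nu(I)\\ \hline
15 & t^{-3} & -27<t^3<216 & 1,\ 2,\ 4,\ 5 & 1\\ \hline
18 & t^{-4} & t^4<64 & 2,\ 3,\ 5,\ 6 & 1\\ \hline
20 & (1+t^3)/27 & t^3>-1/2 & 0,\ 1,\ 2,\ 3 & 1\\ \hline
24 & t^{-3} & t^6-297t^3-729<0 & 1,\ 2,\ 4,\ 5 & 1\\ \hline
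26 & t^{-6} & t^6<108 & 3,\ 4,\ 8,\ 9 & 3\\ \hline
\end{array}
$$
For Equation 20 the contribution to $\nu(I)$ comes from $t^3=1/2$, that is, from
$z=1/18$. In all five cases Theorem \ref{main}(ii) applies.

Finally, multiply the solutions of Equation 25 by $\sqrt z$. The exponents at
$\infty$ become $0,0,1,1$, so $\infty$ is a $K$-point with unipotent monodromy.
The two conifold points are real and have opposite signs. The arc $I$ joining
them through $\infty$ contains no other singular point, and $\nu(I)=0$. The
group is arithmetic by Theorem \ref{main}(iii).
\end{proof}

\end{document}
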